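\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pt}{\partial}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pb}{\phi^{\flat}}
\newcommand{\ps}{\phi^{\sharp}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{On the nonexistence of three-dimensional solitary gravity waves
via semivirial identities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study travelling gravity water waves in $d\geq 2$ horizontal dimensions, at
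finite or infinite depth. We prove that the state of rest is the only irrotational
wave whose surface is flat at infinity and whose kinetic energy is finite. To our
knowledge, fully localized waves had previously been excluded only under a sign
condition on the surface or a smallness condition. The proof compares two
\textit{semivirial} identities, each obtained by dilating a single horizontal
variable. It applies at every speed, and it covers weak solutions, overhanging
surfaces and fluids with any number of layers. We also exclude fully localized waves
without trapped fluid in a continuous stratification, and we show that a solitary
wave with surface tension cannot have an axisymmetric surface.
\end{abstract}

\section{Introduction and main results}
We study the steady gravity water wave problem
\begin{equation}\label{ww}
\left\{
\begin{aligned}
\Delta\phi&=0 &&\text{in }\Omega=\{(x,z)\in\R^d\times\R:-h<z<\eta(x)\},\\
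\pt_z\phi&=0 &&\text{on }z=-h,\\
\pt_z\phi&=(\nabla_x\phi-ce_1)\cdot\nabla_x\eta &&\text{on }z=\eta(x),\\
c\,\pt_1\phi-\tfrac12|\nabla\phi|^2-g\eta&=0 &&\text{on }z=\eta(x).
\end{aligned}\right.
\end{equation}
Here $g>0$ is gravity, $h\in(0,\infty]$ is the depth, $\eta$ is the elevation of the
surface and $\phi$ is the velocity potential. The wave moves with speed $c\in\R$ in
the $x_1$-direction. The second line is omitted when $h=\infty$. A solution is a
\textit{solitary wave} if $\eta(x)\to0$ as $|x|\to\infty$. The physical case is
$d=2$, where such waves are also called fully localized waves or lumps. We refer to
\cite{Survey} for the history of the subject.

For $d=1$ the existence question has been answered. At finite depth there are
solitary waves of small amplitude \cite{FH} and of large amplitude \cite{AT}. At
infinite depth there are none, by the work of Hur \cite{Hur} and of Ifrim and Tataru
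\cite{IT}. Their proofs use conformal mappings, which are not available for
$d\geq2$.

For $d=2$, fully localized waves do exist in the presence of surface tension. They
have been constructed for strong surface tension \cite{GS,BGSW}, for weak surface
tension \cite{BGW1} and in deep water \cite{BGW2}. Without surface tension there are
doubly periodic waves \cite{IP}, but localized waves are not expected. The main result
in this direction is due to Craig \cite{Craig}, who excluded solitary waves with
$\eta\geq0$ by a maximum principle. In deep water, Wheeler \cite{Wheeler} showed under
algebraic decay assumptions that $\eta$ must change sign. Waves that are small in
weighted Sobolev norms are excluded by the dispersive theory of
\cite{GMS,Wu,Wang}. The sign condition is a real restriction, since the lumps that
exist with surface tension do change sign. We know of no earlier result that excludes
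sign-changing solitary waves of \eqref{ww} of arbitrary size. The purpose of this
paper is to prove such a result. We begin with the idea behind it.

\subsubsection*{Semivirial identities}
In his study of the focusing NLS on the waveguide $\R^d\times\T$, Luo \cite{Luo}
replaces the virial by the \textit{semivirial}, which is generated by dilating the
unbounded variables only. This functional sees just a part of the kinetic energy, and
the remaining part has to be recovered by a separate argument. See \cite{Luo2} for an
application to an elliptic problem.

A layer of water is also a waveguide. Dilating the vertical variable produces a
boundary term on the bottom, so we follow \cite{Luo} and leave this variable alone. We
then dilate the horizontal variables one at a time. Put
\[
K_j=\int_\Omega|\pt_j\phi|^2,\qquad K=\int_\Omega|\nabla\phi|^2,\qquad
V=\frac g2\int_{\R^d}\eta^2,\qquad P=\int_\Omega\pt_1\phi .
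\]
Formally, solutions of \eqref{ww} are critical points of $\frac12K+V-cP$. Multiplying
$\phi$ by a constant gives $cP=K$. A dilation of $x_1$ leaves the momentum $P$
unchanged, while a dilation of $x_j$ with $j\geq2$ does not. We therefore expect two
different semivirials to vanish:
\begin{equation}\label{semivirials}
Q_1:=K_1-\tfrac12K-V=0,\qquad Q_j:=K_j+\tfrac12K-V=0\quad(2\leq j\leq d).
\end{equation}
Neither of them has a sign. However, with $\nabla'=(\pt_2,\dots,\pt_d)$,
\begin{equation}\label{difference}
Q_2-Q_1=\int_\Omega|\pt_2\phi|^2+|\nabla'\phi|^2+|\pt_z\phi|^2 .
\end{equation}
As in \cite{Luo}, one component of the kinetic energy is missing. Here it is $K_1$,
and we recover it from the harmonicity of $\phi$.

Several ingredients of this computation have precedents. For $d=1$, integral relations
between $K$, $V$ and $P$ go back to Starr \cite{Starr} and Longuet-Higgins \cite{LH};
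see also Benjamin and Olver \cite{BO}. De Bouard and Saut \cite{dBS} combined Pohozaev
identities in separate directions to exclude localized solitary waves of the KP-II
equation, which is the long wave model of \eqref{ww}. Our argument is a counterpart of
theirs for the full Euler equations. Virial identities orthogonal to the momentum are
also used in scattering theory \cite{Pausader,IKN}.

\subsubsection*{Main results}
\begin{theorem}[Nonexistence of solitary gravity waves]\label{thm main}
Let $d\geq2$, $h\in(0,\infty]$ and $c\in\R$. Suppose that $\eta\in C^1(\R^d)$, with
$\eta>-h$, and $\phi\in C^2(\Omega)\cap C^1(\overline\Omega)$ solve \eqref{ww}, and
that
\[
\lim_{|x|\to\infty}\eta(x)=0\quad\text{and}\quad\nabla\phi\in L^2(\Omega).
\]
Then $\eta\equiv0$ and $\phi$ is constant.
\end{theorem}

There is no assumption on the sign, size, slope, symmetry or decay rate of $\eta$. We
deduce Theorem \ref{thm main} from a more general statement. It concerns weak
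solutions for finitely many immiscible layers, lying below a free surface, below a
rigid lid, or extending to infinite height. The interfaces need no smoothness, and they
may overhang in a bounded region.

\begin{theorem}[Weak solutions and interfacial waves]\label{thm weak}
Let $d\geq2$. Every weak solitary wave in the sense of Definition \ref{def weak} is at
rest: each potential $\phi_i$ is constant, and each layer $\Omega_i$ equals the flat
layer $\Omega_i^0$ up to a null set.
\end{theorem}

Next we allow the density to vary continuously, so that the flow is no longer
irrotational. Let $d=2$ and $h<\infty$, and consider
\begin{equation}\label{euler}
\rho\,(u-ce_1)\cdot\nabla u+\nabla p=-g\rho\,e_z,\qquad\diver u=0\qquad\text{in }\Omega,
\end{equation}
with either $\eta\equiv0$ (rigid lid) or $p=0$ on $z=\eta(x)$ (free surface). We say
that the flow is \textit{stratified by} $\zeta\in C^2(\R^2\times[-h,0])$ if the
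following holds. We have $\pt_r\zeta>0$, $\zeta(x,-h)=-h$ and $\zeta(x,0)=\eta(x)$. The
field $u-ce_1$ is tangent to each surface $z=\zeta(x,r)$, and $\rho=\rho_0(r)$ on that
surface, where $\rho_0\in C^1([-h,0])$ is positive.

\begin{theorem}[Continuous stratification]\label{thm strat}
Let $u,p\in C^2(\overline\Omega)$ solve \eqref{euler}, and let the flow be stratified
by $\zeta$. Assume that
\begin{itemize}
\item[(i)] $u\in L^2(\Omega)$, and $\nabla u\to0$ uniformly as $|x|\to\infty$;
\item[(ii)] $\nabla_x\zeta$ and $\pt_r\zeta-1$ are bounded and square integrable, and
$\inf\pt_r\zeta>0$;
\item[(iii)] no forward trajectory of $u-ce_1$ is bounded.
\end{itemize}
Then $u\equiv0$ and $\zeta(x,r)\equiv r$.
\end{theorem}

Our last result shows how surface tension escapes the argument. We write
$\jb{\nabla\eta}=(1+|\nabla\eta|^2)^{1/2}$ and replace the last line of \eqref{ww} by
\begin{equation}\label{capillary}
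c\,\pt_1\phi-\tfrac12|\nabla\phi|^2-g\eta
=-\sigma\diver\big(\nabla\eta/\jb{\nabla\eta}\big),\qquad\sigma>0.
\end{equation}

\begin{theorem}[Anisotropy of gravity-capillary lumps]\label{thm cap}
Let $(\eta,\phi)$ be as in Theorem \ref{thm main}, but with \eqref{capillary} as the
dynamic condition and with $\eta\in C^2(\R^d)\cap H^1(\R^d)$. Then for $2\leq j\leq d$
\begin{equation}\label{cap identity}
\int_\Omega|\pt_j\phi|^2+|\nabla'\phi|^2+|\pt_z\phi|^2
=\sigma\int_{\R^d}\frac{|\pt_1\eta|^2-|\pt_j\eta|^2}{\jb{\nabla\eta}}\,dx .
\end{equation}
Both sides are positive unless $\phi$ is constant. In particular, $\eta$ cannot be
radial unless $\phi$ is constant.
\end{theorem}

We add some comments on the hypotheses.
\begin{itemize}
\item[(i)] Theorem \ref{thm main} is false for $d=1$ and $h<\infty$ \cite{FH}, and it
is false with surface tension \cite{GS,BGW1,BGW2}.
\item[(ii)] Condition (iii) of Theorem \ref{thm strat} says that the wave carries no
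fluid with it. It holds whenever $u_1\neq c$ throughout $\overline\Omega$. Some such
condition is needed, because a planar travelling vortex dipole solves \eqref{euler}
with constant density under a rigid lid.
\item[(iii)] The theorems concern steady waves of finite kinetic energy. They say
nothing about waves with an infinite-energy wake, or about waves that are
time-periodic in a moving frame.
\end{itemize}

To prove \eqref{semivirials} under such weak assumptions we must deal with two
difficulties.
\begin{itemize}
\item[(i)] The momentum $P$ is not defined, since $\nabla\phi$ need not be integrable.
Indeed, in deep water the expected far field is a dipole \cite{Wheeler}. Moreover,
$\phi$ need not decay, and Hardy's inequality fails on $\R^2$. We split $\phi$ into a
part that is independent of $z$ near the surface and a remainder in $H^1(\Omega)$, and
we compute the momentum of the two parts in different ways.
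\item[(ii)] Truncating the transverse dilation creates errors that are linear in
$\phi$. With a round cut-off they would require control of the trace of $\nabla\phi$ on
the surface. We make them small by using a cut-off that is much longer in the direction
of propagation than across it.
\end{itemize}

\subsubsection*{Outline of the paper}
Section \ref{sec notation} contains the notation and the definition of weak solutions.
In Section \ref{sec irrot} we establish the semivirial identities and prove Theorems
\ref{thm main}, \ref{thm weak} and \ref{thm cap}. Theorem \ref{thm strat} is proved in
Section \ref{sec strat}.

\subsection{Notation and definitions}\label{sec notation}
Throughout, $d\geq2$, $x=(x_1,x')\in\R\times\R^{d-1}$, $\pt_j=\pt_{x_j}$ and
$\nabla=(\nabla_x,\pt_z)$. All functions are real. We write $A\lesssim B$ if
$A\leq CB$ with $C$ independent of the cut-off radii $R$ and $L$. We fix an even
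function $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$.

A layered fluid at rest is given by an integer $N\geq2$, together with heights and
densities
\[
-\infty\leq a_0<a_1<\dots<a_N\leq\infty,\qquad\rho_1>\dots>\rho_N\geq0 .
\]
The container is $\mathcal C=\R^d\times(a_0,a_N)$, and the flat layers are
$\Omega_i^0=\R^d\times(a_{i-1},a_i)$. The hydrostatic pressures are
$\Pi_i(z)=C_i-g\rho_iz$, with constants chosen so that $\Pi_i(a_i)=\Pi_{i+1}(a_i)$ for
$1\leq i<N$. If $\rho_N=0$, the top layer is a vacuum, and all terms containing
$\phi_N$ are omitted below. Problem \eqref{ww} corresponds to
\begin{equation}\label{one layer}
N=2,\quad(a_0,a_1,a_2)=(-h,0,\infty),\quad(\rho_1,\rho_2)=(1,0),\quad
\Pi_1=-gz,\quad\Pi_2=0 .
\end{equation}

\begin{definition}\label{def weak}
A \textit{weak solitary wave} of speed $c\in\R$ consists of disjoint open sets
$\Omega_1,\dots,\Omega_N\subset\mathcal C$, covering $\mathcal C$ up to a null set, and
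of functions $\phi_i$ on $\Omega_i$, with the following properties.
\begin{itemize}
\item[(a)] (Flatness at infinity.) There are continuous functions
$\eta_1,\dots,\eta_{N-1}$ on $\R^d$ with $\eta_i(x)\to a_i$ as $|x|\to\infty$ such that
each $\Omega_i$ differs from $\{\eta_{i-1}(x)<z<\eta_i(x)\}$ by a bounded set. Here
$\eta_0=a_0$ and $\eta_N=a_N$.
\item[(b)] (Finite kinetic energy and balance of mass.) If $\rho_i>0$, then $\Omega_i$
is connected, $\phi_i\in H^1(\Omega_i\cap B)$ for every ball $B$,
$\nabla\phi_i\in L^2(\Omega_i)$, and
\begin{equation}\label{mass}
\int_{\Omega_i}(\nabla\phi_i-ce_1)\cdot\nabla\psi=0
\end{equation}
for every $\psi\in H^1(\Omega_i)$ that vanishes outside a bounded set.
\item[(c)] (Balance of horizontal momentum.) Put
$p_i=\Pi_i(z)+\rho_i(c\,\pt_1\phi_i-\frac12|\nabla\phi_i|^2)$. For $1\leq j\leq d$ and
$\xi\in C_c^\infty(\R^{d+1})$,
\begin{equation}\label{momentum}
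\sum_{i=1}^N\int_{\Omega_i}\rho_i\,\pt_j\phi_i\,(\nabla\phi_i-ce_1)\cdot\nabla\xi
+p_i\,\pt_j\xi=0 .
\end{equation}
\end{itemize}
\end{definition}

For smooth solutions, \eqref{mass} expresses the Laplace equation and the kinematic
boundary conditions, and \eqref{momentum} follows from the continuity of the pressure.
Condition (c) is the horizontal part of the usual formulation by domain variations;
compare \cite{VW}.

For a weak solitary wave we set
\[
K_j=\sum_i\rho_i\int_{\Omega_i}|\pt_j\phi_i|^2,\qquad
K=\sum_i\rho_i\int_{\Omega_i}|\nabla\phi_i|^2,\qquad V=\int_{\mathcal C}W,
\]
where the density of potential energy is
\[
W(x,z):=\max_k\Pi_k(z)-\Pi_i(z)\qquad\text{for }(x,z)\in\Omega_i .
\]
Since $\Pi_k-\Pi_{k+1}=-g(\rho_k-\rho_{k+1})(z-a_k)$, for $a_{i-1}<z<a_i$ the maximum
is attained exactly at $k=i$. Hence $W=0$ on $\Omega_i\cap\Omega_i^0$, and $W>0$ almost
everywhere on $\Omega_i\setminus\Omega_i^0$. In the case \eqref{one layer}, with a graph
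as the surface, $V=\frac g2\int\eta^2$.

Finally, for a single layer $(\Omega,\phi)$ and $1\leq j\leq d$ we define
\begin{equation}\label{def F}
F_j[\phi](\xi):=\int_\Omega\Big(\pt_j\phi\,\nabla\phi\cdot\nabla\xi
-\tfrac12|\nabla\phi|^2\pt_j\xi\Big)
+c\int_\Omega\big(\pt_1\phi\,\pt_j\xi-\pt_j\phi\,\pt_1\xi\big).
\end{equation}
The second integral vanishes when $j=1$. A function of $z$ alone, multiplied by
$\pt_j\xi$, has integral zero over $\mathcal C$. Thus \eqref{momentum} is equivalent to
\begin{equation}\label{momentum2}
\sum_i\rho_iF_j[\phi_i](\xi)=\int_{\mathcal C}W\,\pt_j\xi .
\end{equation}

\section{Nonexistence of irrotational solitary waves}\label{sec irrot}
The aim of this section is to derive \eqref{semivirials} from \eqref{mass} and
\eqref{momentum2}. The main step is Proposition \ref{prop limits}.

\subsection{Some preliminary lemmas}
Fix $\delta\in(0,1)$ smaller than a quarter of each gap $a_i-a_{i-1}$. By Definition
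\ref{def weak} (a) we can choose $R_0,b\geq1$ with the following properties.
\begin{itemize}
\item For $|x|>R_0$ we have $|\eta_i(x)-a_i|<\delta$ for $1\leq i<N$, and the fibre of
$\Omega_i$ over $x$ is the interval $(\eta_{i-1}(x),\eta_i(x))$.
\item Each finite $a_i$ satisfies $|a_i|+1<b/2$, and $\Omega_i$ agrees with
$\Omega_i^0$ in the region $|z|>b/2$.
\end{itemize}
Then $W$ is bounded and vanishes for $|z|>b/2$. Moreover,
\begin{equation}\label{W far}
\int W(x,z)\,dz=\frac g2\sum_{i=1}^{N-1}(\rho_i-\rho_{i+1})(\eta_i(x)-a_i)^2
\qquad\text{for }|x|>R_0 .
\end{equation}

\begin{lemma}[Finiteness of the potential energy]\label{lem V}
A weak solitary wave satisfies $V<\infty$. Consequently $\eta_i-a_i\in L^2(\R^d)$ for
$1\leq i<N$.
\end{lemma}

\begin{proof}
For $L\geq2R\geq2R_0$ we use \eqref{momentum2} with $j=1$ and
\[
\xi=\Big(\int_0^{x_1}\chi(s/R)\,ds\Big)\chi(x_1/L)\,\chi(|x'|/R)\,\chi(z/R).
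\]
The first factor is at most $2R$ in modulus, so $|\nabla\xi|\lesssim1$. Since $F_1$
has no linear term, the left side of \eqref{momentum2} is $O(K)$. We also have
\[
\pt_1\xi=\chi(x_1/R)\chi(|x'|/R)\chi(z/R)+E,
\]
where $|E|\lesssim R/L$ and $E$ is supported in $\{L\leq|x_1|\leq2L,\ |x'|\leq2R\}$. By
\eqref{W far},
\[
\int W|E|\lesssim R^d\sup_{|x|\geq L}\int W(x,z)\,dz\to0\qquad\text{as }L\to\infty .
\]
Therefore $\int W\chi(x_1/R)\chi(|x'|/R)\chi(z/R)\lesssim K$. Fatou's lemma gives
$V<\infty$, and the second claim follows from \eqref{W far}.
\end{proof}

Until the end of Section \ref{sec limits} we fix one layer with $\rho_i>0$ and write
$\Omega$, $\Omega^0$, $\phi$ for $\Omega_i$, $\Omega_i^0$, $\phi_i$. We put
\[
I=(a_{i-1},a_i)\cup(-b,b),\qquad D=\R^d\times I,\qquad
m(x)=\int_\R(\one_\Omega-\one_{\Omega^0})(x,z)\,dz .
\]
The set $I$ is one of the intervals $(-b,b)$, $(-\infty,b)$, $(-b,\infty)$, and $D$
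contains both $\Omega$ and $\Omega^0$. The function $m$ is bounded. For $|x|>R_0$ it is
the displacement of the upper boundary minus that of the lower boundary. Hence Lemma
\ref{lem V} gives
\begin{equation}\label{m L2}
m\in L^2(\R^d).
\end{equation}
The next two lemmas and Proposition \ref{prop limits} use only \eqref{m L2} and parts
(a), (b) of Definition \ref{def weak}.

\begin{lemma}[Splitting of the potential]\label{lem split}
There are functions $f$ on $\R^d$, $\pb$ on $D$ and $\ps$ on $\Omega$ such that
$\phi=\pb+\ps$ in $\Omega$ and
\begin{itemize}
\item[(i)] $f\in H^1_{\rm loc}(\R^d)$ and $\nabla f\in L^2(\R^d)$;
\item[(ii)] $\pb$ is in $H^1$ on bounded parts of $D$, $\nabla\pb\in L^2(D)$, and
$\pb(x,z)=f(x)$ for $|z|<b$;
\item[(iii)] $\ps\in H^1(\Omega)$, and $\ps=0$ for $|z|>2b$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I_0=(a_{i-1}+\delta,a_i-\delta)\cap(-b,b)$. This interval is not empty, and
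$\{|x|>R_0\}\times I_0\subset\Omega$. For $|x|>R_0$ let $\bar\phi(x)$ be the mean of
$\phi(x,\cdot)$ over $I_0$. Define
\[
f=\big(1-\chi(|x|/(2R_0))\big)\bar\phi,\qquad
\pb=\chi(z/b)f+\big(1-\chi(z/b)\big)\phi,\qquad
\ps=\chi(z/b)(\phi-f).
\]
The function $\pb$ is well defined on $D$, because each point of $D$ with $|z|\geq b$
lies in a half-space $\{\pm z>b/2\}$ contained in $\Omega$.

The gradient of $\bar\phi$ is the mean of $\nabla_x\phi$ over $I_0$. It is therefore
square integrable on $\{|x|>R_0\}$, and (i) follows. For $|x|>4R_0$ the fibre
$\Omega_x$ is an interval containing $I_0$, and $f=\bar\phi$. The one-dimensional
Poincar\'e inequality gives, for almost every such $x$,
\[
\int_{\Omega_x\cap(-2b,2b)}|\phi-f|^2\,dz\leq(4b)^2\int_{\Omega_x}|\pt_z\phi|^2\,dz .
\]
On the bounded set $\Omega\cap\{|x|\leq4R_0,\ |z|<2b\}$ both $\phi$ and $f$ are square
integrable. Thus $\phi-f\in L^2(\Omega\cap\{|z|<2b\})$, which together with (i) proves
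(iii). Finally, $\nabla\pb=\nabla f$ for $|z|<b$, and $\nabla\pb=\nabla\phi-\nabla\ps$
in the rest of $D$. This proves (ii).
\end{proof}

\begin{lemma}[Momentum of the long wave part]\label{lem flat}
We have
\[
c\int_{\R^d}m\,\pt_1f\,dx=\int_\Omega\nabla\phi\cdot\nabla\pb .
\]
\end{lemma}

\begin{proof}
For $R\geq2b$ let $A_R=\{(x,z)\in D:R<\max(|x|,|z|)<2R\}$, and let $\gamma_R$ be the
mean of $\pb$ over $A_R$. If $I$ is bounded, then $A_R$ is the product of $I$ and an
annulus, which is connected since $d\geq2$. If $I$ is a half-line, then the sets
$R^{-1}A_R$ are uniformly bi-Lipschitz equivalent to a fixed connected Lipschitz domain.
In both cases Poincar\'e's inequality reads
\[
\|\pb-\gamma_R\|_{L^2(A_R)}\lesssim R\,\|\nabla\pb\|_{L^2(A_R)} .
\]
Hence $\psi_R:=\chi(|x|/R)\chi(z/R)(\pb-\gamma_R)$ satisfies $\nabla\psi_R\to\nabla\pb$
in $L^2(D)$ as $R\to\infty$. In the strip $|z|<b$ neither $\psi_R$ nor $\pb$ depends on
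$z$. It follows that $\pt_1\psi_R(\cdot,0)\to\pt_1f$ in $L^2(\R^d)$.

We now insert $\psi_R$ in \eqref{mass}. The integral of $\pt_1\psi_R$ over $\Omega^0$
is zero, and $\one_\Omega-\one_{\Omega^0}$ is supported in $|z|<b$. Therefore
\[
\int_\Omega\nabla\phi\cdot\nabla\psi_R=c\int_\Omega\pt_1\psi_R
=c\int_{\R^d}m(x)\,\pt_1\psi_R(x,0)\,dx .
\]
By \eqref{m L2} we may let $R\to\infty$.
\end{proof}

\subsection{The semivirial identities}\label{sec limits}
For $R\geq2b$ we set $L=R^{d+2}$ and define
\begin{equation}\label{multipliers}
\xi_R^1=x_1\,\chi(|x|/R)\chi(z/R),\qquad
\xi_R^j=x_j\,\chi(x_1/L)\chi(|x'|/R)\chi(z/R)\quad(2\leq j\leq d).
\end{equation}
For every $j$, the function $\xi^j_R$ does not depend on $z$ in the strip $|z|<2b$, and
\begin{equation}\label{xi bounds}
|\nabla\xi_R^j|\lesssim1,\qquad\nabla\xi_R^j\to e_j\quad\text{pointwise as }R\to\infty .
\end{equation}
For $j\geq2$ we have in addition
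\begin{equation}\label{xi bounds 2}
|\nabla\pt_j\xi_R^j|\lesssim R^{-1},\qquad
|\pt_1\xi_R^j|+|\pt_1\pt_j\xi_R^j|\lesssim R/L .
\end{equation}

\begin{proposition}[Contribution of one layer]\label{prop limits}
As $R\to\infty$,
\[
F_1[\phi](\xi_R^1)\to\int_\Omega|\pt_1\phi|^2-\tfrac12|\nabla\phi|^2,\qquad
F_j[\phi](\xi_R^j)\to\int_\Omega|\pt_j\phi|^2+\tfrac12|\nabla\phi|^2\quad(2\leq j\leq d).
\]
\end{proposition}

\begin{proof}
We divide the proof into three steps.

\subsubsection*{Step 1: The quadratic terms}
By \eqref{xi bounds} and dominated convergence, the first integral in \eqref{def F}
tends to $\int_\Omega|\pt_j\phi|^2-\frac12|\nabla\phi|^2$. This settles the case $j=1$.
From now on let $j\geq2$, write $\xi=\xi_R^j$, and put
\[
\Lambda_R(\psi):=c\int_\Omega\big(\pt_1\psi\,\pt_j\xi-\pt_j\psi\,\pt_1\xi\big).
\]
It remains to show that
$\Lambda_R(\phi)=\Lambda_R(\pb)+\Lambda_R(\ps)\to\int_\Omega|\nabla\phi|^2$.

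\subsubsection*{Step 2: The long wave part}
The integrand of $\Lambda_R(\pb)$ equals $\pt_1(\pb\pt_j\xi)-\pt_j(\pb\pt_1\xi)$. It is
defined on all of $D$, and its integral over $\Omega^0$ vanishes. On the support of
$\one_\Omega-\one_{\Omega^0}$ it does not depend on $z$. Consequently
\[
\Lambda_R(\pb)=c\int_{\R^d}m\,\big(\pt_1f\,\pt_j\xi-\pt_jf\,\pt_1\xi\big)\big|_{z=0}\,dx .
\]
Since $m\nabla f\in L^1(\R^d)$, dominated convergence and Lemma \ref{lem flat} yield
\begin{equation}\label{limit flat}
\Lambda_R(\pb)\to c\int_{\R^d}m\,\pt_1f\,dx=\int_\Omega\nabla\phi\cdot\nabla\pb .
\end{equation}

\subsubsection*{Step 3: The remainder}
By the product rule,
\[
\Lambda_R(\ps)=c\int_\Omega\pt_1(\ps\pt_j\xi)
-c\int_\Omega\big(\pt_j\ps\,\pt_1\xi+\ps\,\pt_1\pt_j\xi\big).
\]
The function $\ps\pt_j\xi$ is admissible in \eqref{mass}, so the first term equals
$\int_\Omega\nabla\phi\cdot\nabla(\ps\pt_j\xi)$. By \eqref{xi bounds},
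\eqref{xi bounds 2} and $\ps\in H^1(\Omega)$, we have
$\nabla(\ps\pt_j\xi)\to\nabla\ps$ in $L^2(\Omega)$.

The integrand of the second term is supported in
$\{|x_1|\leq2L,\ |x'|\leq2R,\ |z|\leq2b\}$, a set of measure $O(LR^{d-1})$. By
\eqref{xi bounds 2} and the Cauchy--Schwarz inequality, this term is bounded by a
constant times
\[
\frac RL\,(LR^{d-1})^{1/2}\,\|\ps\|_{H^1(\Omega)}=R^{-1/2}\|\ps\|_{H^1(\Omega)} .
\]
Hence $\Lambda_R(\ps)\to\int_\Omega\nabla\phi\cdot\nabla\ps$. Adding
\eqref{limit flat} completes the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{thm weak} and \ref{thm main}}
\begin{proof}[Proof of Theorem \ref{thm weak}]
We insert $\xi_R^j$ in \eqref{momentum2} and let $R\to\infty$. By Lemma \ref{lem V} and
\eqref{xi bounds}, the right side tends to $V$. Proposition \ref{prop limits}, applied
to each layer with $\rho_i>0$, then gives the identities \eqref{semivirials}:
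\[
K_1-\tfrac12K=V,\qquad K_j+\tfrac12K=V\quad(2\leq j\leq d).
\]
Subtracting the first from the one with $j=2$, we obtain
\[
0=K_2+K-K_1=\sum_i\rho_i\int_{\Omega_i}|\pt_2\phi_i|^2+|\nabla'\phi_i|^2+|\pt_z\phi_i|^2 .
\]
Thus $\nabla'\phi_i=0$ and $\pt_z\phi_i=0$ in $\Omega_i$ whenever $\rho_i>0$. By
\eqref{mass} the function $\phi_i$ is harmonic, so $\pt_1^2\phi_i=0$ as well. Hence
$\nabla\phi_i$ is constant on the connected set $\Omega_i$. This set has infinite
measure and $\nabla\phi_i\in L^2(\Omega_i)$, so $\nabla\phi_i=0$.

It follows that $V=K_1-\frac12K=0$. Since $W>0$ almost everywhere on each
$\Omega_i\setminus\Omega_i^0$, all these sets are null. Both families of layers cover
$\mathcal C$ up to a null set, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
We use the data \eqref{one layer} with $\Omega_1=\Omega$, $\Omega_2=\{z>\eta(x)\}$ and
$\phi_1=\phi$, and we verify Definition \ref{def weak}. Part (a) is clear. Let
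$p=c\,\pt_1\phi-\frac12|\nabla\phi|^2-gz$, and consider the vector fields
\[
S_0=\nabla\phi-ce_1,\qquad S_j=\pt_j\phi\,(\nabla\phi-ce_1)+p\,e_j\quad(1\leq j\leq d).
\]
They belong to $C^1(\Omega)\cap C(\overline\Omega)$. They are divergence free, because
$\Delta\phi=0$ and $(\nabla\phi-ce_1)\cdot\nabla\pt_j\phi=-\pt_jp$. Their normal
components vanish on the bottom, where $\pt_z\phi=0$ and the normal is vertical. They
also vanish on the surface, by the last two lines of \eqref{ww}.

We apply the divergence theorem in $\{-h+\varepsilon<z<\eta(x)-\varepsilon\}$ and let
$\varepsilon\to0$. This gives $\int_\Omega S_j\cdot\nabla\xi=0$ for $0\leq j\leq d$ and
all $\xi\in C_c^\infty(\R^{d+1})$. For $j\geq1$ this is \eqref{momentum}. For $j=0$ it
gives \eqref{mass} by density, since $\pt\Omega$ is of class $C^1$. Theorem
\ref{thm weak} now shows that $\phi$ is constant and $\eta\equiv0$.
\end{proof}

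\subsection{Proof of Theorem \ref{thm cap}}
\begin{proof}
Parts (a) and (b) of Definition \ref{def weak} hold as in the previous proof, and
$m=\eta\in L^2(\R^d)$ by assumption. Hence Proposition \ref{prop limits} applies, and
$V=\frac g2\int\eta^2<\infty$. The only change is that the pressure on the surface is
now given by \eqref{capillary}. Let $\xi=\xi_R^j$, which does not depend on $z$ near
the surface. The divergence theorem for $\xi S_j$, followed by two integrations by
parts in $x$, gives
\begin{align*}
F_j[\phi](\xi)-\int W\pt_j\xi
&=\sigma\int_{\R^d}\diver\Big(\frac{\nabla\eta}{\jb{\nabla\eta}}\Big)\,\pt_j\eta\;\xi\,dx\\
&=\sigma\int_{\R^d}\big(\jb{\nabla\eta}-1\big)\pt_j\xi
-\frac{\pt_j\eta\,\nabla\eta\cdot\nabla_x\xi}{\jb{\nabla\eta}}\,dx .
\end{align*}
Since $\nabla\eta\in L^2(\R^d)$, we may let $R\to\infty$. With $Q_j$ defined by the
expressions in \eqref{semivirials}, we find
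\[
Q_j=\sigma\int_{\R^d}\jb{\nabla\eta}-1-\frac{|\pt_j\eta|^2}{\jb{\nabla\eta}}\,dx
\qquad(1\leq j\leq d).
\]
Subtracting $Q_1$ from $Q_j$ gives \eqref{cap identity}. If the left side of
\eqref{cap identity} is zero, then $\phi$ is constant by the argument in the proof of
Theorem \ref{thm weak}. If $\eta$ is radial, then the right side is zero.
\end{proof}

\section{Nonexistence in a continuously stratified fluid}\label{sec strat}
In this section we prove Theorem \ref{thm strat}. The flow has no potential, but we
shall see that its restriction to each surface of constant $r$ is irrotational. This
is enough to recover the relation $cP=K$.

We regard all unknowns as functions of $(x,r)\in\R^2\times[-h,0]$ through the
substitution $z=\zeta(x,r)$. From now on, unless we say otherwise, $\nabla$ and
$\diver$ act in $x$ at fixed $r$. Write $u=(v,w)$, where $v$ is horizontal, and put
\[
U=v-ce_1,\qquad J=\pt_r\zeta,\qquad\alpha=v+w\nabla\zeta,\qquad
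q=\pt_1\alpha_2-\pt_2\alpha_1 .
\]
The volume element is $J\,dx\,dr$. By assumptions (i) and (ii), the functions $v$, $w$,
$\alpha$, $\nabla\zeta$ and $J-1$ belong to $L^2(dx\,dr)$.

The tangency condition reads $w=U\cdot\nabla\zeta$. It implies that the derivative
along $u-ce_1$ becomes $U\cdot\nabla$ in the new variables. Incompressibility becomes
$J\diver v=\pt_rv\cdot\nabla\zeta-\pt_rw$, and the right side equals $-U\cdot\nabla J$.
Thus
\begin{equation}\label{iso mass}
w=U\cdot\nabla\zeta,\qquad\diver(JU)=0 .
\end{equation}

\subsection{Vanishing of the potential vorticity}
The following lemma is a steady form of Ertel's classical theorem.

\begin{lemma}\label{lem pv}
Under the assumptions of Theorem \ref{thm strat} we have $q\equiv0$.
\end{lemma}

\begin{proof}
We divide \eqref{euler} by $\rho_0(r)$ and add $\nabla\zeta$ times its vertical
component to its horizontal component. This gives
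\[
U\cdot\nabla v+(U\cdot\nabla w)\nabla\zeta=-\nabla(p/\rho_0+g\zeta).
\]
Using $w=U\cdot\nabla\zeta$, we deduce for $k=1,2$ that
\[
U\cdot\nabla\alpha_k+\alpha\cdot\pt_kU=\pt_k\big(\tfrac12|u|^2-p/\rho_0-g\zeta\big).
\]
Subtracting $\pt_k(U\cdot\alpha)$ from both sides, we see that $q\,(-U_2,U_1)$ is a
gradient. Hence $\diver(qU)=0$. Here
$q=\pt_1v_2-\pt_2v_1+\pt_1w\,\pt_2\zeta-\pt_2w\,\pt_1\zeta$ is of class $C^1$. Together
with \eqref{iso mass} this gives $U\cdot\nabla(q/J)=0$, so $q/J$ is constant along
trajectories. By assumptions (i) and (ii), $q/J\to0$ as $|x|\to\infty$. By (iii), every
trajectory reaches arbitrarily large values of $|x|$. Therefore $q=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm strat}}
\begin{proof}
Define the momentum by the absolutely convergent integral
\[
P:=\iint\rho_0\big((J-1)v_1-w\,\pt_1\zeta\big)\,dx\,dr .
\]

\subsubsection*{Step 1: Momentum and kinetic energy}
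For almost every $r$, the fields $JU+ce_1=Jv-c(J-1)e_1$ and $\alpha$ belong to
$L^2(\R^2)$. The first is divergence free by \eqref{iso mass}, and the second is curl
free by Lemma \ref{lem pv}. By Plancherel's theorem they are orthogonal. Using
$w=U\cdot\nabla\zeta$ we compute
\[
(JU+ce_1)\cdot\alpha=J\big(|v|^2+w^2\big)-c\big((J-1)v_1-w\,\pt_1\zeta\big).
\]
We multiply by $\rho_0$ and integrate, which gives
\begin{equation}\label{strat 1}
\iint\rho_0J\,(v_1^2+v_2^2+w^2)\,dx\,dr=cP .
\end{equation}

\subsubsection*{Step 2: The difference of the two semivirials}
To eliminate the pressure we perform the two dilations at once. Let
$\Psi=x_1x_2\,\chi(|x|/R)$ and $\Xi=(\pt_2\Psi,-\pt_1\Psi)$. The field $\Xi$ is
divergence free and compactly supported in $x$. It equals $(x_1,-x_2)$ for $|x|<R$, and
$|\nabla\Xi|\lesssim1$.

In the original variables, the horizontal components of \eqref{euler} say that the
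fields $\rho u_j(u-ce_1)+p\,e_j$, $j=1,2$, are divergence free in $\Omega$. Their normal
components vanish on the bottom and on the top, for a rigid lid as well as for a free
surface. We test them with $\Xi_j$ and sum over $j$. The pressure drops out because
$\diver\Xi=0$, and we obtain
\[
\iint\rho_0J\,v\cdot(v\cdot\nabla)\Xi\,dx\,dr=c\iint\rho_0J\,v\cdot\pt_1\Xi\,dx\,dr .
\]
On the right we write $Jv=\alpha+(J-1)v-w\nabla\zeta$. For each $r$ we have
$\int\alpha\cdot\pt_1\Xi\,dx=\int q\,\pt_1\Psi\,dx=0$. The remaining part
$(J-1)v-w\nabla\zeta$ is integrable. Hence dominated convergence gives, as
$R\to\infty$,
\begin{equation}\label{strat 2}
\iint\rho_0J\,(v_1^2-v_2^2)\,dx\,dr=cP .
\end{equation}

\subsubsection*{Step 3: Conclusion}
Subtracting \eqref{strat 2} from \eqref{strat 1}, we find
$\iint\rho_0J(2v_2^2+w^2)\,dx\,dr=0$. Thus $v_2=w=0$. Lemma \ref{lem pv} now says that
$\pt_2v_1=0$. Since $v_1$ is square integrable, $v_1=0$, and so $u\equiv0$.

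Assumption (iii) then forces $c\neq0$, and the first equation in \eqref{iso mass} gives
$\pt_1\zeta=0$. Hence the square integrable function $J-1$ does not depend on $x_1$, so
it vanishes. Since $\zeta(x,-h)=-h$, we conclude that $\zeta(x,r)\equiv r$.
\end{proof}

\end{document}
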